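\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal H}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The Faber--Krahn inequality for polyharmonic operators of every order\\ in dimensions two, three, and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every integer $m\geq3$ and in dimensions $n=2,3,4$, balls are the only minimizers of the first Dirichlet eigenvalue of $(-\Delta)^m$ among open sets of given measure. No assumption is made on the regularity or topology of the set, or on the sign of its eigenfunctions. The result follows from a sharp lower bound for the eigenvalue in terms of the analytic content, obtained by writing the energy as a sum of squares. In the plane we also get a stability estimate with the optimal exponent and an explicit constant.
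\end{abstract}

\section{Introduction}

For $s>1$, the Dirichlet problem for $(-\Delta)^s$ has no general maximum principle. For a range of orders it fails even on ellipsoids, as shown by Abatangelo, Jarohs, and Salda\~na \cite{ajs}. First eigenfunctions can change sign \cite{coffman}, and symmetrization need not decrease the energy \cite{aj}. A basic question is which extremal properties of the ball survive the loss of these tools. The best known of them is the Faber--Krahn inequality, which for $s=2$ is Rayleigh's conjecture on the clamped plate.

In this paper we prove this inequality for all higher integer orders in dimensions up to four. For a nonempty open set $\Omega\subset\R^n$ and an integer $m\geq1$, let
\[
\lambda_m(\Omega):=\inf\Big\{\int_\Omega u\,(-\Delta)^mu\;:\;u\in C_c^\infty(\Omega),\ \int_\Omega u^2=1\Big\}.
\]

\begin{theorem}\label{thm:fk}
Let $n\in\{2,3,4\}$ and let $m\geq3$ be an integer. If $\Omega\subset\R^n$ is open, $0<|\Omega|<\infty$, and $B$ is a ball with $|B|=|\Omega|$, then
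\begin{equation}\label{fk}
\lambda_m(\Omega)\geq\lambda_m(B).
\end{equation}
Equality holds if and only if $\Omega$ is a ball.
\end{theorem}

We deduce \eqref{fk} from a stronger statement. Call a field $\Theta\in C^\infty(\Omega;\R^n)$ \emph{admissible} if $\nabla\Theta$ is symmetric and $\dv\Theta=n$. The \emph{analytic content} of $\Omega$ is
\[
\varrho(\Omega):=\inf\big\{\sup\nolimits_\Omega|\Theta|\;:\;\Theta\text{ admissible}\big\}.
\]
In the plane, this is the uniform distance from $\bar z$ to the holomorphic functions. By a theorem of Gardiner, Ghergu, and Sj\"odin \cite{ggs}, $\varrho(\Omega)$ is at most the radius of a ball of measure $|\Omega|$. We write $B_1$ for the unit ball.

\begin{theorem}\label{thm:content}
Let $n$ and $m$ be as in Theorem~\ref{thm:fk}. For every nonempty open set $\Omega\subset\R^n$ with $\varrho(\Omega)<\infty$,
\[
\lambda_m(\Omega)\geq\lambda_m(B_1)\,\varrho(\Omega)^{-2m}.
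\]
\end{theorem}

In the plane this gives a quantitative form of \eqref{fk}. Let $\mathcal A(\Omega)$ be the infimum of $|\Omega\triangle B|/|\Omega|$ over the disks $B$ with $|B|=|\Omega|$.

\begin{corollary}\label{cor:stab}
Under the assumptions of Theorem~\ref{thm:fk}, if $n=2$, then
\[
\lambda_m(\Omega)\geq\Big(1+\frac m8\,\mathcal A(\Omega)^2\Big)\lambda_m(B).
\]
The exponent $2$ is optimal.
\end{corollary}

The closest earlier results are the following.
\begin{enumerate}[label=\it\roman*)]
\item For $m=1$, \eqref{fk} is the theorem of Faber and Krahn. Its sharp quantitative form is in \cite{bdv}.
\item For $m=2$, Szeg\H{o} \cite{szego} proved \eqref{fk} assuming that a first eigenfunction has one sign. Building on work of Talenti \cite{talenti}, this assumption was removed by Nadirashvili \cite{nad} for $n=2$ and by Ashbaugh and Benguria \cite{ab} for $n=2,3$.
\item Recent preprints settle the remaining dimensions for $m=2$: see \cite{suragan,dsz1} for $n=4,5$ and \cite{dsz2} for $n\geq6$. They build a scalar function from $u$ and $|\nabla u|$ and compare energies by adding divergence terms.
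\item For general $m$, balls are critical shapes \cite{bl}, and an open minimizer exists in the dimensions considered here \cite{ley}. See \cite{dhn} for the regularity of its eigenfunctions and \cite{bf} for estimates as $m\to\infty$.
\item In dimension one, Abatangelo and Jarohs \cite{aj} proved the Faber--Krahn inequality for every real order $s>1$.
\end{enumerate}
We know of no published proof of \eqref{fk} for any $m\geq3$ and $n\geq2$.

Like the proofs in \textit{iii)}, ours adds divergence terms designed on the ball. It does not pass through a second-order problem, however, and all its terms are quadratic in $u$. Let $U(|x|^2)$ be the first eigenfunction of $B_1$. Given an admissible field with $|\Theta|\leq1$, we use $|\Theta|^2$ in place of $|x|^2$, and we divide the trace-free part of $\nabla^ku$ by $U^{(k)}(|\Theta|^2)$ for every $k\leq m$. For $k=0$ this is the classical ground state substitution. The outcome is an exact identity, Theorem~\ref{thm:id}, which expresses $\int u(-\Delta)^mu-\lambda_m(B_1)\int u^2$ as a combination of squares. Its coefficients are functions of one variable, and we show that they are nonnegative.

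The cases $n\geq5$ and noninteger orders are not settled here. The identity holds in every dimension $n\geq2$, but our proof of the sign conditions uses the estimates of Proposition~\ref{prop:U}, which we obtain only for $n\leq4$.

\medskip
Section~\ref{sec:not} collects the definitions and the auxiliary facts. We prove the identity in Section~\ref{sec:id} and study its coefficients in Section~\ref{sec:sign}. Section~\ref{sec:proofs} contains the proofs of the results stated above. The estimates on $U$ are proved in the Appendix.

\section{Notation and definitions}\label{sec:not}

Throughout, $n\in\{2,3,4\}$, $m\geq3$, and $h:=n/2$. All functions are real.

\subsection{Admissible fields}

We use the following result. It goes back to \cite{ahlfors,alexander} for $n=2$, and was conjectured by Gustafsson and Khavinson for $n\geq3$.

\begin{theorem}[\cite{ggs}]\label{thm:ggs}
Let $\omega\subset\R^n$ be a bounded domain with smooth boundary. The infimum of $\sup_{x\in\omega}|x-F(x)|$, over the fields $F\in C(\overline\omega)\cap C^1(\omega)$ with zero divergence and zero curl, is at most $(|\omega|/|B_1|)^{1/n}$.
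\end{theorem}

Admissible fields have harmonic components. Hence a bounded sequence of them has a subsequence converging locally in $C^\infty$, and $\varrho(\Omega)$ is attained when it is finite. Exhaust $\Omega$ by smooth bounded open sets, apply Theorem~\ref{thm:ggs} to their components, and pass to the limit. This gives, for every open set,
\begin{equation}\label{content}
\varrho(\Omega)\leq(|\Omega|/|B_1|)^{1/n}.
\end{equation}

For an admissible field with $|\Theta|\leq1$ we put
\[
t:=|\Theta|^2,\qquad X:=\tfrac12\nabla t,\qquad M:=\nabla\Theta-\mathrm{Id},\qquad \Xi:=\Theta-X=-M\Theta.
\]
The matrix $M$ is trace-free. Therefore, with $|M|$ its Frobenius norm,
\begin{equation}\label{fields}
\dv X=n+|M|^2,\qquad\dv\Xi=-|M|^2,\qquad|\Xi|^2\leq t|M|^2.
\end{equation}
In particular $\Delta t>0$, so $0\leq t<1$ in $\Omega$.

\subsection{Trace-free derivatives}

Let $\cH_k$ be the space of harmonic polynomials in $\zeta\in\R^n$ that are homogeneous of degree $k$, with scalar product $\langle P,Q\rangle=P(\partial)Q$, and let $\cH_{-1}=\{0\}$. Set
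\[
\nu_k:=h+k-1,\qquad\alpha_0:=0,\qquad\alpha_k:=\frac k{2\nu_k}\in\Big(0,\frac12\Big]\quad\text{for }k\geq1.
\]
The next lemma is classical algebra of spherical harmonics. We prove it in order to fix the normalization.

\begin{lemma}\label{lem:alg}
There are linear maps $Y^+:\cH_k\to\cH_{k+1}$, depending linearly on $Y\in\R^n$ and of norm at most $|Y|$, with the following property. If $Y^-$ is the adjoint of $Y^+$ and $\pi_k(\xi):=(\xi^+)^k1$, then
\begin{equation}\label{alg}
\xi^-\pi_{k+1}=|\xi|^2\pi_k,\qquad(Y\cdot\xi)\,\pi_k=(1-\alpha_k)\,Y^-\pi_{k+1}+\alpha_k\,Y^+\xi^-\pi_k .
\end{equation}
In particular, $|\pi_k(\xi)|=|\xi|^k$.
\end{lemma}

\begin{proof}
For $P\in\cH_k$, let $T_YP:=(Y\cdot\zeta)P-|\zeta|^2\partial_YP/(2\nu_k)$, omitting the last term if $k=0$. This is the only harmonic polynomial congruent to $(Y\cdot\zeta)P$ modulo $|\zeta|^2$. Thus the maps $T_Y$ commute, the adjoint of $T_Y$ is $\partial_Y$, and
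\begin{equation}\label{comm}
\partial_YT_\xi=Y\cdot\xi+T_\xi\partial_Y-\nu_k^{-1}T_Y\partial_\xi\qquad\text{on }\cH_k,\ k\geq1.
\end{equation}
The numbers $c_k:=(k+1)(1-\alpha_k)$ satisfy $c_0=1$ and $c_k=1+(1-\nu_k^{-1})c_{k-1}$. Let $Z_k:=T_\xi^k1$. By \eqref{comm} with $Y=\xi$ and induction, $\|T_\xi\|^2\leq c_k|\xi|^2$ on $\cH_k$ and $\partial_\xi Z_{k+1}=c_k|\xi|^2Z_k$. A second induction gives
\[
\partial_YZ_{k+1}=(k+1)(Y\cdot\xi)Z_k-c_k'|\xi|^2T_YZ_{k-1}
\]
with constants $c_k'$, and the choice $Y=\xi$ shows that $c_k'=(k+1)\alpha_k$. The maps $Y^+:=c_k^{-1/2}T_Y$ on $\cH_k$ have the required properties.
\end{proof}

Let $D:=-\frac12\nabla$, and let $D^\pm$ be the operators obtained by substituting $D$ for $Y$ in $Y^\pm$. Then $D(\phi(t))=-\phi'(t)X$, and $\int\langle D^+a,b\rangle=-\int\langle a,D^-b\rangle$ if $a$ or $b$ has compact support. For $u\in C_c^\infty(\Omega)$ define
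\[
v_k:=\pi_k(D)u .
\]
By \eqref{alg} and Plancherel's theorem,
\begin{equation}\label{vk}
D^+v_k=v_{k+1},\qquad D^-v_{k+1}=D^+D^-v_k\quad(k\geq1),\qquad\int|v_m|^2=4^{-m}\int u\,(-\Delta)^mu .
\end{equation}

\subsection{The radial profile}

Given $\Lambda>0$ and a function $U$ on $[0,1]$, write $U_k:=(-1)^kU^{(k)}$ and $p_k:=U_{k+1}/U_k$. For $0\leq k\leq m-1$, let
\begin{equation}\label{fdef}
f_k(t):=\Lambda\int_0^1(1-\theta)^k\theta^{h-1}U(t\theta)\,d\theta,\qquad b_k:=-\frac{f_k'}{f_k}.
\end{equation}
An integration by parts gives
\begin{equation}\label{frec}
hf_0+tf_0'=\Lambda U,\qquad(h+k)f_k+tf_k'=kf_{k-1}\quad(1\leq k\leq m-1).
\end{equation}

\begin{proposition}\label{prop:U}
There are $\Lambda>0$, $U\in C^\infty([0,1])$, and constants $\delta_k\geq0$ such that, for $0\leq k\leq m-1$ and $t,\tau\in[0,1)$:
\begin{enumerate}[label=\rm(\alph*)]
\item $U$ is a nonzero series $\sum_{a\geq m}\kappa_a(1-t)^a$ with $\kappa_a\geq0$, and $U_m=f_{m-1}/(m-1)!$;
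\item $p_m(\tau)<p_{m-1}(t)$ and $p_k'=p_k(p_k-p_{k+1})>0$;
\item $b_k'\leq\delta_kb_k$ and $(1+2\delta_kt)\,b_k<p_k$.
\end{enumerate}
\end{proposition}

The proof is in the Appendix. We fix such $U$ and $\Lambda$. Note that $U_k>0$ on $[0,1)$ for $k\leq m$, and that $U_k(1)=0$ for $k<m$. On functions of $t=|x|^2$, the operator $-\Delta$ acts as $-4(h+t\partial_t)\partial_t$. Hence, by (a) and \eqref{frec},
\[
(-\Delta)^m\big[U(|x|^2)\big]=4^m\prod_{k=0}^{m-1}(h+k+t\partial_t)\,U_m=4^m\Lambda\,U\qquad\text{in }B_1 .
\]
Since $U(|x|^2)\in H_0^m(B_1)$, it follows that
\begin{equation}\label{ball}
\lambda_m(B_1)\leq4^m\Lambda .
\end{equation}

\section{An integral identity}\label{sec:id}

We first define the coefficients. By convention, $f_k$ and all the coefficients below are zero when their index is $m$ or larger. For $k=m-1,\dots,0$, define $K_k$, $\gamma_k$, and $L_k$ by
\begin{equation}\label{KL}
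-K_k'=\gamma_k:=U_kf_k+K_{k+1},\qquad-L_k'=U_k|f_k'|+L_{k+1},\qquad K_k(1)=L_k(1)=0 .
\end{equation}
These functions are positive on $[0,1)$, and
\begin{equation}\label{gamma}
-\gamma_k'=U_{k+1}f_k+U_k|f_k'|+\gamma_{k+1}.
\end{equation}
Let also
\begin{align*}
P_k&:=p_kL_k-L_{k+1},\\
Q_k&:=U_{k+1}(f_k-f_{k+1})+2p_kK_{k+1}-p_k^2K_k-K_{k+2},\\
R_k&:=U_k|f_k'|-P_k-L_k^2/K_k .
\end{align*}

Next we define the squares. Fix an admissible field with $|\Theta|\leq1$ and a function $u\in C_c^\infty(\Omega)$. Functions of one variable are evaluated at $t=|\Theta|^2$. Put
\[
y_k:=v_k/U_k\qquad(0\leq k\leq m).
\]
At each point of $\Omega$ and for each $k\leq m-1$, we equip the two spaces $\cH_{k\pm1}\times\R^n$ with the bilinear form
\[
\big[(a,Y),(a',Z)\big]:=\langle a,a'\rangle+\langle a,Z^\pm y_k\rangle+\langle a',Y^\pm y_k\rangle+(Y\cdot Z)\,|y_k|^2 .
\]
It is positive semidefinite, because $|Y^\pm y_k|\leq|Y||y_k|$. We write $[\,\cdot\,]^2$ for its quadratic form and $\widehat Y:=(0,Y)$. Finally, let
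\[
e_k:=(y_{k+1},-X),\qquad d_k:=\big(-U_k^{-1}D^-v_k,\;p_kX\big),\qquad z_k:=d_k-\nu_k\,(y_{k-1},0),
\]
where $y_{-1}:=0$.

\begin{theorem}\label{thm:id}
With this notation,
\begin{align}
\int_\Omega\big(|v_m|^2-\Lambda u^2\big)=\sum_{k=0}^{m-1}\frac1{k!}\int_\Omega\bigg\{&2\alpha_kK_k\Big[z_k+\frac{L_k}{K_k}\widehat\Xi\Big]^2+(1-2\alpha_k)K_k\Big[p_ke_k-\frac{L_k}{K_k}\widehat\Xi\Big]^2\notag\\
&+P_k\big[e_k-\widehat\Xi\big]^2+(Q_k-P_k)[e_k]^2\notag\\
&+\Big(R_k|\Xi|^2+\big(\tfrac12\gamma_k-L_k\big)|M|^2\Big)|y_k|^2\bigg\}.\label{id}
\end{align}
\end{theorem}

\begin{proof}
All integrands are smooth and compactly supported in $\Omega$. Let $w_k:=\langle X^+y_k,y_{k+1}\rangle$, so that
\begin{equation}\label{wk}
[\widehat X,e_k]=w_k-|X|^2|y_k|^2,\qquad2w_k=|y_{k+1}|^2+|X|^2|y_k|^2-[e_k]^2 .
\end{equation}

\emph{Step 1: three relations at a fixed order.} By \eqref{alg}, $(Y\cdot D)v_k=(1-\alpha_k)Y^-v_{k+1}+\alpha_kY^+D^-v_k$. Since $DU_k=p_kU_kX$, this gives
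\begin{equation}\label{A}
Y\cdot D|y_k|^2=2(1-\alpha_k)p_k[\widehat Y,e_k]-2\alpha_k[\widehat Y,d_k].
\end{equation}

Let $k\geq1$ and $\phi:=K_k/U_k^2$, so that $\phi'=(2p_kK_k-\gamma_k)/U_k^2$. By \eqref{vk},
\[
\int\langle D^+(\phi v_k),v_{k+1}\rangle=\int\langle D^-(\phi v_k),D^-v_k\rangle .
\]
Expanding both sides, we obtain
\begin{equation}\label{B}
\int K_k[d_k]^2=\int\Big\{K_kp_k^2[e_k]^2+\gamma_k\big(p_k[\widehat X,e_k]+[\widehat X,d_k]\big)\Big\}.
\end{equation}

Moreover, $[d_k,(y_{k-1},0)]=-\langle D^-y_k,y_{k-1}\rangle$ and $D^+y_{k-1}=p_{k-1}(y_k-X^+y_{k-1})$. Hence, for $k\geq1$,
\begin{equation}\label{C}
\int K_k\big[d_k,(y_{k-1},0)\big]=\int\Big\{\gamma_kw_{k-1}+K_kp_{k-1}\big(|y_k|^2-w_{k-1}\big)\Big\}.
\end{equation}

\emph{Step 2: summation over the orders.} By \eqref{fields},
\[
\int\gamma_k\,X\cdot D|y_k|^2=\int\big(\gamma_k'|X|^2+h\gamma_k+\tfrac12\gamma_k|M|^2\big)|y_k|^2 .
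\]
We use this and \eqref{A} with $Y=X$ to eliminate $[\widehat X,d_k]$ from \eqref{B}. The result is
\[
\int2\alpha_kK_k[d_k]^2=\int\Big\{2\alpha_kK_kp_k^2[e_k]^2+2p_k\gamma_k[\widehat X,e_k]-\big(\gamma_k'|X|^2+h\gamma_k+\tfrac12\gamma_k|M|^2\big)|y_k|^2\Big\}.
\]
This also holds for $k=0$, by \eqref{A} alone. Now expand $[z_k]^2$, using \eqref{C} and $2\alpha_k\nu_k=k$. Sum with the weights $1/k!$, and shift the index in the terms carrying the factor $k$. With
\[
\omega_k:=p_k\gamma_k-\gamma_{k+1}+p_kK_{k+1}=Q_k+p_k^2K_k,
\]
we find
\begin{align*}
\sum_{k=0}^{m-1}\frac1{k!}\int2\alpha_kK_k[z_k]^2=\sum_{k=0}^{m-1}\frac1{k!}\int\Big\{&2\alpha_kK_kp_k^2[e_k]^2+2\omega_kw_k-(2p_k\gamma_k+\gamma_k')|X|^2|y_k|^2\\
&-2p_kK_{k+1}|y_{k+1}|^2\\
&+\big((h+k)K_{k+1}-h\gamma_k-\tfrac12\gamma_k|M|^2\big)|y_k|^2\Big\}.
\end{align*}
By \eqref{wk}, \eqref{KL}, and \eqref{gamma}, the expression in braces equals
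\begin{multline*}
-\big(Q_k+(1-2\alpha_k)p_k^2K_k\big)[e_k]^2+\big(U_k|f_k'||X|^2-\tfrac12\gamma_k|M|^2\big)|y_k|^2\\
+(U_{k+1}f_k-\gamma_{k+1})|y_{k+1}|^2+\big(k\gamma_k-(h+k)U_kf_k\big)|y_k|^2 .
\end{multline*}
By \eqref{frec} and Proposition~\ref{prop:U}(a), the second line, summed with the weights $1/k!$, gives
\[
|v_m|^2-\Lambda u^2-\sum_{k=0}^{m-1}\frac1{k!}\,t\,U_k|f_k'||y_k|^2 .
\]
Therefore
\begin{multline}\label{half}
\int\big(|v_m|^2-\Lambda u^2\big)=\sum_{k=0}^{m-1}\frac1{k!}\int\Big\{2\alpha_kK_k[z_k]^2+\big(Q_k+(1-2\alpha_k)p_k^2K_k\big)[e_k]^2\\
+\big(U_k|f_k'|(t-|X|^2)+\tfrac12\gamma_k|M|^2\big)|y_k|^2\Big\}.
\end{multline}

\emph{Step 3: the term without a sign.} We have $t-|X|^2=|\Xi|^2+2X\cdot\Xi$. To remove the last summand, let $q:=\sum_{k<m}L_k|y_k|^2/k!$. By \eqref{KL} and \eqref{A},
\begin{align*}
\Xi\cdot Dq=\sum_{k=0}^{m-1}\frac1{k!}\Big\{&(U_k|f_k'|+L_{k+1})\,X\cdot\Xi\,|y_k|^2+2(1-\alpha_k)p_kL_k[\widehat\Xi,e_k]\\
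&-2\alpha_kL_k[\widehat\Xi,z_k]-kL_k\langle\Xi^+y_{k-1},y_k\rangle\Big\}.
\end{align*}
After shifting the index in the last term, this becomes
\[
\Xi\cdot Dq=\sum_{k=0}^{m-1}\frac1{k!}\Big\{U_k|f_k'|\,X\cdot\Xi\,|y_k|^2+\big(P_k+(1-2\alpha_k)p_kL_k\big)[\widehat\Xi,e_k]-2\alpha_kL_k[\widehat\Xi,z_k]\Big\}.
\]
By \eqref{fields}, $\int(2\,\Xi\cdot Dq+q|M|^2)=0$. Subtracting this integral from \eqref{half} turns the braces there into
\begin{multline*}
2\alpha_kK_k[z_k]^2+4\alpha_kL_k[\widehat\Xi,z_k]+\big(Q_k+(1-2\alpha_k)p_k^2K_k\big)[e_k]^2\\
-2\big(P_k+(1-2\alpha_k)p_kL_k\big)[\widehat\Xi,e_k]+\Big(U_k|f_k'||\Xi|^2+\big(\tfrac12\gamma_k-L_k\big)|M|^2\Big)|y_k|^2 .
\end{multline*}
In both spaces $[\widehat\Xi]^2=|\Xi|^2|y_k|^2$, so completing the squares gives \eqref{id}.
\end{proof}

\section{Sign of the coefficients}\label{sec:sign}

We use the following elementary fact. Suppose that a signed measure on an interval has total mass zero and changes sign once, from negative to positive. Then every increasing function has a nonnegative integral against it.

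\begin{lemma}\label{lem:PQ}
For $0\leq k\leq m-1$, we have $0<P_k\leq Q_k$ on $[0,1)$.
\end{lemma}

\begin{proof}
By \eqref{fdef}, the functions $g_j:=f_j-f_{j+1}$, $0\leq j\leq m-1$, are positive and strictly decreasing, and $f_k=\sum_{j\geq k}g_j$. Fix $k$ and $t<1$, and put $p:=p_k(t)$. For $k\leq j\leq m-1$ and $\tau\in[t,1]$, let
\[
\chi_j(\tau):=\frac{(\tau-t)^{j-k}}{(j-k)!},\qquad G_j(\tau):=\int_t^\tau g_j .
\]
By Taylor's formula, $\int_t^1\chi_jU_{j+1}=U_k(t)$. It follows that
\[
K_k(t)=\sum_{j=k}^{m-1}\int_t^1\chi_jG_jU_{j+1}\,d\tau,\qquad L_k(t)=\sum_{j=k}^{m-1}\int_t^1\chi_j\big(g_j(t)-g_j\big)U_{j+1}\,d\tau,
\]
because the right-hand sides solve \eqref{KL}. Replacing $\chi_j$ by $\chi_j'$ in these formulas raises the index $k$ by one. In particular,
\[
P_k(t)=\sum_{j=k}^{m-1}\int_t^1(p\chi_j-\chi_j')\big(g_j(t)-g_j\big)U_{j+1}\,d\tau .
\]
The term with $j=k$ is positive. For $j>k$, the function $(p\chi_j-\chi_j')U_{j+1}$ has integral $pU_k(t)-U_{k+1}(t)=0$ and changes sign once, from negative to positive. These terms are thus nonnegative, and $P_k>0$.

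For the second inequality, consider the measures on $(t,1]$ given by
\[
\sigma_j:=\chi_j\,(p_{j+1}-p)\,U_{j+1}\,d\tau+\chi_j(1)U_{j+1}(1)\,\varepsilon_1,
\]
where $\varepsilon_1$ is the unit mass at $1$. Since $p_{j+1}U_{j+1}=-U_{j+1}'$, an integration by parts shows that $\sigma_j$ has total mass $U_{k+1}(t)-pU_k(t)=0$. It changes sign once, from negative to positive, by Proposition~\ref{prop:U}(b). Indeed, if $j<m-1$, there is no atom and $p_{j+1}$ is increasing. If $j=m-1$, the density is negative because $p_m<p_{m-1}(t)\leq p$.

The function
\[
H_j(\tau):=G_j\,\frac{p\chi_j-\chi_j'}{\chi_j}=p\,G_j(\tau)-(j-k)\frac{G_j(\tau)}{\tau-t}
\]
is increasing, as $g_j$ is positive and decreasing. Integrating by parts and using $G_j(t)=0$, we get
\[
0\leq\int H_j\,d\sigma_j=\int_t^1\Big(g_j\,(p\chi_j-\chi_j')+G_j\,(2p\chi_j'-p^2\chi_j-\chi_j'')\Big)U_{j+1}\,d\tau .
\]
We sum over $j$. The first summands add up to $U_{k+1}(t)g_k(t)-P_k$, and the second ones to $2pK_{k+1}-p^2K_k-K_{k+2}$. The total is $Q_k-P_k$.
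\end{proof}

The coefficient $R_k$ need not be estimated on its own, since the term with $|M|^2$ absorbs its negative part.

\begin{lemma}\label{lem:R}
For $0\leq k\leq m-1$ there is a continuous function $N_k>0$ on $[0,1)$ such that
\[
R_k|\Xi|^2+\big(\tfrac12\gamma_k-L_k\big)|M|^2\geq N_k|M|^2\qquad\text{in }\Omega .
\]
\end{lemma}

\begin{proof}
Let $\psi_k:=U_k|f_k'|-P_k$. From \eqref{KL} and $p_k'=p_k(p_k-p_{k+1})$ we compute
\[
-\psi_k'=\psi_{k+1}+U_kf_k''+(p_k-p_{k+1})P_k\geq\psi_{k+1}+U_kf_k'' .
\]
Next, with $r:=L_k/K_k$,
\[
-\Big(\frac{L_k^2}{K_k}\Big)'=U_k\big(2r|f_k'|-r^2f_k\big)+2rL_{k+1}-r^2K_{k+1}\leq U_k\frac{(f_k')^2}{f_k}+\frac{L_{k+1}^2}{K_{k+1}},
\]
where the last term is absent if $k=m-1$. Since $f_k''-(f_k')^2/f_k=-b_k'f_k$, Proposition~\ref{prop:U}(c) yields
\[
-R_k'\geq R_{k+1}-\delta_kU_k|f_k'| .
\]
As $t\uparrow1$, we have $K_k=O((1-t)^2)$, $L_k=O(K_k)$, and $p_k=O((1-t)^{-1})$, so $R_k\to0$. Define $S_k\geq0$ by
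\[
-S_k'=S_{k+1}+\delta_kU_k|f_k'|,\qquad S_k(1)=0,\qquad S_m=0 .
\]
By downward induction, $R_k\geq-S_k$. In view of \eqref{fields}, the inequality of the lemma holds with $N_k:=\frac12\gamma_k-L_k-tS_k$. Finally, $N_k(1)=0$ and, by \eqref{KL} and \eqref{gamma},
\[
-N_k'=N_{k+1}+S_k+\tfrac12U_kf_k\big(p_k-(1+2\delta_kt)b_k\big).
\]
Proposition~\ref{prop:U}(c) and another downward induction give $N_k>0$ on $[0,1)$.
\end{proof}

\section{Optimality of the ball}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:content}]
After a dilation we may assume that $\varrho(\Omega)=1$. Choose an admissible field with $|\Theta|\leq1$. By Lemmas~\ref{lem:PQ} and~\ref{lem:R}, each of the five terms in the braces of \eqref{id} is nonnegative. We keep two of those with $k=0$. Since $|Y^+1|=|Y|$, we obtain
\begin{equation}\label{rem}
\int_\Omega\big(|v_m|^2-\Lambda u^2\big)\geq\int_\Omega\Big(P_0\,|y_1-\Theta^+y_0|^2+N_0\,|M|^2y_0^2\Big)\geq0
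\end{equation}
for every $u\in C_c^\infty(\Omega)$. By \eqref{vk} and \eqref{ball}, $\lambda_m(\Omega)\geq4^m\Lambda\geq\lambda_m(B_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fk}]
Inequality \eqref{fk} follows from Theorem~\ref{thm:content}, \eqref{content}, and scaling.

Suppose now that $|\Omega|=|B_1|$ and $\lambda_m(\Omega)=\lambda_m(B_1)$. By \eqref{content} there is an admissible field with $|\Theta|\leq1$, and the previous proof shows that $\lambda_m(\Omega)=4^m\Lambda$. As $|\Omega|<\infty$, the embedding of $H_0^m(\Omega)$ into $L^2(\Omega)$ is compact, so there is a first eigenfunction $u$. By Fatou's lemma, \eqref{rem} extends to $u$, and its left-hand side vanishes.

Thus $My_0=0$ and $y_1=\Theta^+y_0=X^+y_0$ almost everywhere. Hence $D^+y_0=0$, which means that $y_0=u/U(t)$ is constant on each component of $\Omega$. Let $\Omega_0$ be a component on which this constant $c$ is not zero. Then $M=0$ on $\Omega_0$, so $\Theta=x-x_0$ there for some $x_0$. Consequently,
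\[
\Omega_0\subset x_0+B_1\qquad\text{and}\qquad u=c\,U(|x-x_0|^2)\quad\text{in }\Omega_0 .
\]
Since $2m>n$, the function $u$ is continuous on $\R^n$ and vanishes on $\partial\Omega_0$. As $U>0$ on $[0,1)$, the set $\partial\Omega_0$ does not meet $x_0+B_1$. Hence $\Omega_0=x_0+B_1$, and $|\Omega|=|B_1|$ leaves no room for other components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
We keep track of the loss in the argument of Ahlfors and Beurling \cite{ahlfors}. Let $|\Omega|=\pi$. The field
\[
\Theta(x):=\frac1\pi\int_\Omega\frac{x-y}{|x-y|^2}\,dy
\]
is admissible. Fix $x$ and a unit vector $e$, and let $g(y):=e\cdot(x-y)/|x-y|^2$. The set $E_r:=\{g>1/(2r)\}$ is a disk of radius $r$, and $\int_{E_r}g=\pi r$.

Write $|\Omega\setminus E_1|=\pi a$, so that $\mathcal A(\Omega)\leq2a$. The integral of $g$ does not decrease if we replace $\Omega\cap E_1$ by $E_{\sqrt{1-a}}$, and $\Omega\setminus E_1$ by $E_{\sqrt{1+a}}\setminus E_1$. Therefore
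\[
e\cdot\Theta(x)\leq\sqrt{1-a}+\sqrt{1+a}-1\leq1-\frac{a^2}4\leq1-\frac{\mathcal A(\Omega)^2}{16}.
\]
The inequality now follows from Theorem~\ref{thm:content} and Bernoulli's inequality.

For optimality, take the image of $B_1$ under $\operatorname{diag}(\exp\varepsilon,\exp(-\varepsilon))$, whose asymmetry is of order $|\varepsilon|$. The Rayleigh quotient of the transplanted function $U(|x|^2)$ is smooth and even in $\varepsilon$, so it equals $\lambda_m(B_1)+O(\varepsilon^2)$.
\end{proof}

\appendix
\section{Estimates for the radial profile}

For $0\leq k\leq m-1$, let
\[
\delta_k:=\frac{\big(h(h+1)-(k+1)(m-h-1)\big)_+}{(h+k+1)(h+k+2)} .
\]
Since $h\leq2$ and $m\geq h+1$, we have $\delta_0\leq\frac12$, and $\delta_k\leq\frac3{10}$ for $k\geq1$.

\begin{lemma}\label{lem:hyp}
Let $U=\sum_{a\geq m}\kappa_a(1-t)^a\in C^m([0,1])$ be nonzero, with $\kappa_a\geq0$. Then the functions in \eqref{fdef} satisfy
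\[
b_k(0)=\frac{h\,p_0(0)}{h+k+1},\qquad b_k\geq\frac{mh}{h+k+1+(m-h-1)t},\qquad b_k'\leq\delta_kb_k .
\]
\end{lemma}

\begin{proof}
The first formula is a quotient of beta integrals. The second is linear in $f_k$. The third says that $f_k''+\delta_k|f_k'|\geq(f_k')^2/f_k$, and this is preserved under sums by the Cauchy--Schwarz inequality. We may therefore assume that $U=(1-t)^a$ with $a\geq m$.

Put $c:=h+k+1$, $\ell:=a-h-1\geq0$, $b:=b_k$, and $w:=b'/b$. Then $f_k$ is a multiple of ${}_2F_1(-a,h;c;t)$, and the hypergeometric equation reads
\[
ah/b=c+\ell t-t(1-t)(b-w).
\]
Since $b(b-w)=f_k''/f_k\geq0$, we get $b\geq ah/(c+\ell t)$. This bound is nondecreasing in $a$, which proves the second claim.

Differentiating the equation gives
\begin{equation}\label{w}
t(1-t)w'=\big(1-2t+t(1-t)w\big)b-(1-2t)w-\ell-ahw/b .
\end{equation}
At $t=0$ we have $b(0)=ah/c$ and
\[
w(0)=\frac{b(0)-\ell}{c+1}=\frac{h(h+1)-(k+1)\ell}{c(c+1)} .
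\]
Thus $\delta_*:=\max\{w(0),0\}$ is at most each of $\delta_k$, $b(0)/(c+1)$, and $h/(h+2)\leq\frac12$. As $c(1-\delta_*)>1$, it follows that $\delta_*(2+c\delta_*)<b(0)$. Hence every $\delta>\delta_*$ close enough to $\delta_*$ satisfies $\delta<1$ and
\[
\delta(2+c\delta)<\eta\,b(0),\qquad\text{where }\eta:=\min\{1,2-2\delta\}.
\]
Suppose that $w$ reaches such a value $\delta$ for the first time at $t\in(0,1]$. Then $w'(t)\geq0$ and $b(t)\leq b(0)e^{\delta t}\leq b(0)/(1-\delta t)$. Moreover, $1-2t+t(1-t)\delta\leq(1-\delta t)(1-\eta t)$. So the right-hand side of \eqref{w} is at most
\begin{multline*}
(1-\eta t)b(0)-(1-2t)\delta-\ell-c\delta(1-\delta t)\\
=(c+1)\big(w(0)-\delta\big)-t\big(\eta\,b(0)-\delta(2+c\delta)\big)<0 .
\end{multline*}
This is a contradiction, and so $w\leq\delta_*\leq\delta_k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:U}]
Let $\beta:=h$ if $n\leq3$, and $\beta:=\frac{2m+1}{m+1}$ if $n=4$.

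\emph{Proof of \rm(a).} Let $\mathcal C$ be the set of power series $W$ in $1-t$ with nonnegative coefficients such that $W(0)=1$ and $e^{\beta t}W$ is nondecreasing on $[0,1]$. This set is nonempty, convex, closed in $C([0,1])$, and equi-Lipschitz, hence compact. To $W\in\mathcal C$ we associate
\[
U(t):=\int_t^1\frac{(\tau-t)^{m-1}}{(m-1)!}\,W(\tau)\,d\tau\qquad\text{and}\qquad\mathcal TW:=\frac{f_{m-1}}{f_{m-1}(0)} .
\]
The map $\mathcal T$ is continuous and does not depend on $\Lambda$. It preserves the sign of the coefficients, because $1-t\theta=(1-\theta)+\theta(1-t)$. To see that $\mathcal T\mathcal C\subset\mathcal C$, it remains to prove that $b_{m-1}\leq\beta$.

We have $p_0(0)=(m-1)\int_0^1\tau^{m-2}W\big/\int_0^1\tau^{m-1}W$. By Chebyshev's integral inequality, this quotient is at most its value for $W=e^{-\beta\tau}$. That value is $m+\mu$, where $\mu$ is the mean of $a\in\{0,1,2,\dots\}$ with respect to the weights $\beta^a/(a+m)!$. Explicitly,
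\[
\mu=\beta-m+\frac m\Sigma,\qquad\Sigma:=\sum_{a\geq0}\frac{m!\,\beta^a}{(a+m)!}.
\]
The mean $\mu$ increases with $\beta$ and decreases with $m$, so only two cases need to be evaluated. For $(m,\beta)=(3,\frac74)$, five terms give $\Sigma>1.646$. For $(m,\beta)=(4,2)$, four terms give $\Sigma>1.57$. In both cases $\mu<0.575$. By Lemma~\ref{lem:hyp},
\begin{equation}\label{bbound}
b_k(t)\leq\beta_k\,e^{\delta_kt},\qquad\text{where }\beta_k:=\frac{h(m+0.575)}{h+k+1}.
\end{equation}
We always have $\beta_{m-1}\leq h(m+1)/(m+h)\leq\beta$. This suffices if $\delta_{m-1}=0$, which holds except in the three cases of Table~\ref{tab}. In those cases, the table shows that $\beta_{m-1}e^{\delta_{m-1}}\leq\beta$.

\begin{table}[ht]
\centering
\begin{tabular}{c||c|c|c|c|c}
$(n,m)$ & $\delta_{m-1}$ & $\beta_{m-1}$ & $\beta_{m-1}e^{\delta_{m-1}}$ & $\beta$ & $1+\frac{mh}{4m-2}$\\ \hline
$(3,3)$ & $1/11$ & $<1.2$ & $<1.32$ & $3/2$ & $29/20$\\
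$(4,3)$ & $1/5$ & $1.43$ & $<1.747$ & $7/4$ & $8/5$\\
$(4,4)$ & $1/21$ & $1.525$ & $<1.61$ & $9/5$ & $11/7$
\end{tabular}
\caption{The cases with $\delta_{m-1}>0$.}\label{tab}
\end{table}

By Schauder's theorem, $\mathcal T$ has a fixed point $W\in\mathcal C$. It is smooth, since $\mathcal T$ gains $m$ derivatives. We choose $\Lambda$ so that $f_{m-1}(0)=(m-1)!$. Then $U_m=W=f_{m-1}/(m-1)!$, and (a) holds. In addition, $0<p_m=b_{m-1}\leq\beta$.

\emph{Proof of \rm(b).} We claim that $\int_0^1W<1/\beta$. For $n=2$, this holds because $W$ is strictly decreasing. For $n=3$, Lemma~\ref{lem:hyp} gives $p_m\geq3/(3+t)$, so that
\[
\int_0^1W\leq\int_0^1\frac{27}{(3+t)^3}\,dt=\frac{21}{32}<\frac23 .
\]
For $n=4$, we use that $U(t)<U(0)(1-t)^m$ on $(0,1)$. It gives
\[
\int_0^1W<m(m+1)\int_0^1\!\!\int_0^1(1-\theta)^{m-1}\theta\,(1-t\theta)^m\,dt\,d\theta=\frac{m+1}{2m+1}.
\]
The claim says that $p_{m-1}(0)>\beta$. The relation $p_k'=p_k(p_k-p_{k+1})$ follows from the definitions, and $p_m\leq\beta$. Hence $p_{m-1}$ is strictly increasing and stays above $\beta$.

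If $k\leq m-2$ and $p_{k+1}$ is strictly increasing, then
\[
U_{k+1}(t)=\int_t^1p_{k+1}U_{k+1}>p_{k+1}(t)\,U_k(t).
\]
Thus $p_k>p_{k+1}$ and $p_k'>0$, and (b) follows by downward induction.

\emph{Proof of \rm(c).} The first inequality is part of Lemma~\ref{lem:hyp}. For the second we use \eqref{bbound} and the bound $p_k\geq(m-k)/(1-t)$, which follows from (a).

If $k=0$, then $\beta_0\leq\frac23(m+0.575)\leq\frac45m$ and
\[
(1-t)(1+2\delta_0t)e^{\delta_0t}\leq(1-t^2)e^{t/2}\leq e^{1/16}<\tfrac54 .
\]

If $1\leq k\leq m-2$, then $\beta_k<2(m+1)/(k+3)\leq m-k$ and $(1+2\delta_kt)e^{\delta_kt}\leq e^t\leq1/(1-t)$.

If $k=m-1$ and $\delta_{m-1}=0$, the inequality is $p_m<p_{m-1}$, which is part of (b).

There remain the three cases of Table~\ref{tab}, with $k=m-1$. By Lemma~\ref{lem:hyp}, $p_m\geq b_*:=mh/(2m-1)$. Hence
\[
p_{m-1}\geq\frac{b_*}{1-e^{-b_*(1-t)}}\geq\frac1{1-t}+\frac{b_*}2=1+\frac{mh}{4m-2}+\frac t{1-t}.
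\]
On the other hand, $3\delta_{m-1}<1$ and $3\delta_{m-1}\beta_{m-1}<1$, so
\[
(1+2\delta_{m-1}t)\,b_{m-1}\leq\frac{\beta_{m-1}}{1-3\delta_{m-1}t}\leq\beta_{m-1}+\frac t{1-t}.
\]
The table shows that $\beta_{m-1}<1+mh/(4m-2)$, and the proof is complete.
\end{proof}

\end{document}
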